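\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathfrak B}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}

\title{Gog and GOGAm pentagons are equienumerated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Biane and Cheballah conjectured that left Gog and GOGAm trapezoids of the same shape are equienumerated, and proved it for one or two diagonals. We prove it for any number of diagonals. More generally we prove their conjecture on pentagons, for all shapes and with a prescribed bottom entry. The same method proves Krattenthaler's conjecture on the minima and maxima of Gog and Magog trapezoids, which contains a conjecture of Mills, Robbins and Rumsey.
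\end{abstract}

\maketitle

\section{Introduction}

Alternating sign matrices and totally symmetric self-complementary plane partitions are counted by the same numbers. They are encoded by two families of Gelfand-Tsetlin triangles, called Gog and Magog, and one way to explore the relation between them is to cut the triangles and compare the pieces. Mills, Robbins and Rumsey \cite{MRR} conjectured that keeping a given number of diagonals on the right gives equienumerated trapezoids, and Zeilberger \cite{Z} proved this. They also proposed a refinement by two statistics, which Krattenthaler \cite{K} extended to trapezoids with a third parameter and proved for one diagonal. For two diagonals, without the statistics, there is a bijection of Bettinelli \cite{Be}.

Biane and Cheballah \cite{BC1,BC2} replaced Magog triangles by their images under the Sch\"utzenberger involution, the GOGAm triangles, which can also be cut on the left. In \cite{BC2} they conjectured that left Gog and GOGAm trapezoids are equienumerated, even when the bottom entry is fixed, and that so are the pentagons obtained by cutting on three sides. They gave bijections for left trapezoids with at most two diagonals and for $(n,3,3,3)$ pentagons. Since then Fischer \cite{F} has found constant term formulas for Gog pentagons and for both sides of Krattenthaler's conjecture, and Gangl \cite{Ga} has proposed a further conjecture on Gog pentagons. To our knowledge the general cases have remained open.

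In this paper we prove these three conjectures of \cite{BC2} (numbered 7.2, 7.3 and 9.5 there) in a common stronger form, and we prove Krattenthaler's conjecture. The proofs are not bijective.

We compare both kinds of pentagons with a third family, the Magog arrays. On the GOGAm side the comparison refines Proctor's theorem on rectangular and trapezoidal plane partitions \cite{P}, whose treatment in \cite{HPPW} suggested the shape of these arrays. On the Gog side we follow the plan of \cite{Z}: write both numbers as residues, then symmetrize under the group of signed permutations. The main new ingredients are a recursion for GOGAm pentagons (Proposition \ref{rec}) and an evaluation of the symmetrized sum over the upper boundary of a Gog pentagon (Proposition \ref{key}).

Section 2 contains the definitions and section 3 the results. Section 4 deals with GOGAm pentagons. Sections 5 and 6 introduce the polynomials and the contour integrals which are applied to Magog arrays in section 7 and to Gog pentagons in section 8. The last section treats minima and maxima.

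\section{Basic definitions}

\subsection{Triangles}
We use the conventions of \cite{BC2}. A \emph{Gelfand-Tsetlin triangle} of size $n$ is an array of positive integers $(X_{i,j})_{n\geq i\geq j\geq1}$ with $X_{i+1,j}\leq X_{i,j}\leq X_{i+1,j+1}$. Row $n$ is the top row, and $X_{1,1}$ is the \emph{bottom entry}. We write $X^r_i=X_{i,i+1-r}$ for the $r$-th entry from the right in row $i$.

The triangle is \emph{Gog} if its rows increase strictly and its top row is $1,\dots,n$. It is \emph{Magog} if $X_{j,j}\leq j$ for all $j$, and \emph{GOGAm} if its image by the Sch\"utzenberger involution is Magog.

\subsection{Trapezoids and pentagons}
\begin{definition}
Let $1\leq k,l,m\leq n$. An $(n,k,l,m)$ Gog (resp.\ GOGAm) pentagon is the restriction of a Gog (resp.\ GOGAm) triangle of size $n$ to the positions $(i,j)$ with $j\leq k$, $i-j<l$ and $i\leq m$.
\end{definition}

The $(n,k)$ left trapezoids are the case $l=m=n$, and the $(n,l)$ right trapezoids the case $k=m=n$. Lowering the parameters without changing the set of positions, we can and shall assume that
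$$k,l\leq m\leq k+l-1 .$$
The reflection $X_{i,j}\mapsto n+1-X_{i,i+1-j}$ exchanges the $(n,k,l,m)$ and the $(n,l,k,m)$ Gog pentagons.

Given $n$ and $l$, a \emph{strip} of height $i$ is an array of integers $X^r_j$, with $1\leq r\leq l$ and $r\leq j\leq i$, such that
$$X^{r+1}_{j+1}\leq X^r_j\leq X^r_{j+1},\qquad X^{r+1}_j<X^r_j,\qquad j+1-r\leq X^r_j\leq n,$$
each inequality being required when its terms are defined.

\begin{lemma}\label{strip}
Restriction is a bijection from the strips of height $m$ satisfying $X^r_j=n+1-r$ for $j\geq k+r$ to the $(n,k,l,m)$ Gog pentagons.
\end{lemma}
\begin{proof}
A Gog triangle remains Gog when every $X_{i,j}$ with $j>k$ is given its largest possible value $n-i+j$, so every pentagon comes from a unique such strip. Conversely, complete the rows of a strip by $X_{i,j}=j$ for $i-j\geq l$. Then build each higher row by inserting a missing element of $\{1,\dots,n\}$ in the preceding one. The result is a Gog triangle.
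\end{proof}

\subsection{Magog arrays}
Partitions are completed by zeros, and their length is the number of nonzero parts. Put
$$\mu_r=\min(m+1-r,\ k+l+1-2r).$$

\begin{definition}
An $(n,k,l,m)$ Magog array is a sequence of partitions $D^r$, $1\leq r\leq\min(k,l)$, where $D^r$ has length at most $\mu_r$, such that
$$D^1_s\leq n-s\quad(1\leq s\leq m),\qquad D^{r+1}_s\leq D^r_{s+1}\quad(s\geq1).$$
We put $\beta=1+\sum_r(D^r_1-D^r_2)$.
\end{definition}

By $X^r_{n+1-s}=D^r_s+1$, all remaining entries being $1$, such an array is a Magog triangle, and $\beta$ is the statistic $\beta_{Magog}$ of \cite{BC2}.

\section{Results}

\begin{theorem}\label{main}
For all $n,k,l,m$ and $b$, the $(n,k,l,m)$ Gog and GOGAm pentagons with bottom entry $b$ are equienumerated. Their number is that of the $(n,k,l,m)$ Magog arrays with $\beta=b$ if $l\leq k$, and with $\beta=n+1-b$ if $k\leq l$.
\end{theorem}

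\begin{cor}
For all $k\leq n$ and all $b$, there are as many $(n,k)$ left Gog trapezoids as $(n,k)$ left GOGAm trapezoids with bottom entry $b$.
\end{cor}

For example, for the shape $(4,2,2,3)$ the three families have $5,9,9,5$ elements for $b=1,2,3,4$.

Now take $k=m$, and define
\begin{align*}
G_l(u,v)&=\sum_X u^{\#\{j\,:\,X^1_j=n\}}\,v^{\#\{j\,:\,X^l_j=j+1-l\}},\\
M_l(u,v)&=\sum_D u^{\#\{s\leq m\,:\,D^1_s=n-s\}}\,v^{\#\{s\leq m+1-l\,:\,D^l_s=0\}},
\end{align*}
where $X$ runs over the Gog pentagons and $D$ over the Magog arrays of shape $(n,m,l,m)$. After reflecting $X$ and adding $1$ to the entries of $D$, these are the $(n-m,m,l)$ Gog and Magog trapezoids of \cite{K}. In the terminology used there, $u$ counts the minima of a Gog trapezoid and the maxima of a Magog trapezoid, while $v$ does the opposite.

\begin{theorem}\label{kratt}
For all $1\leq l\leq m\leq n$ one has $G_l(u,v)=M_l(u,v)$.
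\end{theorem}

This is the conjecture of \cite{K}, see also \cite[Conjecture 1]{F}. The case $m=n$ is Conjecture $7'$ of \cite{MRR}, and the case $m=n$, $u=v=1$ is Zeilberger's theorem.

\section{GOGAm pentagons}

\subsection{Tableaux}
A Gelfand-Tsetlin triangle $X$ corresponds to the semistandard tableau $T$ whose row $r$ contains $X^r_i-1$ letters $\leq i$. Its bottom entry is $1+|T|_1$, where $|T|_1$ is the number of letters $1$. A \emph{row} is a weakly increasing word, and a tableau with rows $R_1,\dots,R_p$ is identified with the word $R_p\cdots R_1$.

For a word $W$, let $L_s(W)$ be the maximal length of a weakly increasing subword with letters $\geq s$. The partition $L(W)=(L_1(W),L_2(W),\dots)$ depends only on the Knuth class of $W$, and $L_1(T)$ is the length of the first row of $T$. The Sch\"utzenberger involution $S$ reverses words and replaces each letter $i$ by $n+1-i$ (for these facts see \cite[Chapter 3 and Appendix A.1]{Fu}). Hence $S(X)_{j,j}=1+L_{n+1-j}(T)$, and we recover the criterion of \cite{BC1}: $X$ is GOGAm if and only if $L_s(T)\leq n-s$ for $1\leq s\leq n$.

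Let $\T(k,l)$ be the set of tableaux with at most $l$ rows in which the letters of row $r$ are at most $k+r-1$.

\begin{lemma}\label{tab}
The $(n,k,l,m)$ GOGAm pentagons correspond bijectively to the $T\in\T(k,l)$ with $L_{m+1}(T)=0$ and $L_s(T)\leq n-s$ for $s\leq m$.
\end{lemma}
\begin{proof}
In the tableau of a GOGAm triangle, delete the rows of index $>l$ and, in row $r$, the letters $>\min(m,k+r-1)$. What remains is a tableau which carries the same information as the pentagon. It satisfies the inequalities because it is a subword. Conversely, a tableau as in the statement is GOGAm and is not changed by the deletion.
\end{proof}

Let $N_{k,l}(D)$ be the sum of $t^{|T|_1}$ over the $T\in\T(k,l)$ with $L(T)=D$. It vanishes if $D$ has length $>k+l-1$, and $\T(k,0)$ consists of the empty tableau.

\begin{prop}\label{rec}
Let $k,l\geq1$, let $D$ have length at most $k+l-1$, and put $D'=(D_2,D_3,\dots)$. Then $N_{1,l}(D)=t^{D_1}$ and, for $k\geq2$,
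$$N_{k,l}(D)=t^{D_1-D_2}\sum_{E\subset D'}N_{k-1,l-1}(E).$$
\end{prop}

\subsection{Two lemmas}
If the row $R$ contains $c_s$ letters $s$, then $L_s(RW)=c_s+\max(L_s(W),L_{s+1}(RW))$. So if $E=L(W)$ has length at most $h$, the map $R\mapsto D=L(RW)$ is a bijection from rows with letters $\leq h$ to partitions $D\supset E$ of length at most $h$, and
\begin{equation}\label{row}
|R|=\sum_s\bigl(D_s-\max(E_s,D_{s+1})\bigr).
\end{equation}
The first lemma is a flagged form of a determinant from last passage percolation \cite{J}. Put $\zeta=(1-z)/z$, and expand all functions of $z$ at $z=0$.

\begin{lemma}\label{det}
Let $\kappa\geq1$ and $p,e\geq0$, and let $D$ have length at most $\kappa+p$. The sum of $\prod_r x_r^{|R_r|}$ over the rows $R_0,\dots,R_p$, where $R_r$ has letters $\leq\kappa+r$ and $L(R_p\cdots R_01^e)=D$, is equal to
\begin{equation}\label{detf}
\det\bigl([z^{D_s}]\,\zeta^{i-s}f_i\bigr)_{1\leq i,s\leq\kappa+p},
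\end{equation}
where $f_i$ is $\prod_{r:\,\kappa+r\geq i}(1-x_rz)^{-1}$, multiplied by $z^e$ if $i=1$.
\end{lemma}
\begin{proof}
Consider determinants of this form, of any size $h$ and with arbitrary power series $f_i$, as functions of $D$ which vanish on partitions of length $>h$. For $h=1$ and $f_1=z^e$ we get the indicator function of $L(1^e)$.

Appending $f_{h+1}=1$ does not change the function. Indeed the new row is zero if $D_{h+1}>0$, and otherwise the new column is $(0,\dots,0,1)$.

It remains to see that prefixing a row $R$ with letters $\leq h$ and weight $x^{|R|}$ divides every $f_i$ by $1-xz$. Let $U_s(j)$ be the column $([z^j]\zeta^{i-s}f_i)_{i\leq h}$, and $V_s(j)$ the same column after this division. Then $U_s(j)=V_s(j)-xV_s(j-1)$, and $U_s(j)=U_{s+1}(j+1)-U_{s+1}(j)$, a relation also satisfied by $V$. It follows that
$$\sum_{j=E_{s+1}}^{D_s}x^{D_s-\max(j,D_{s+1})}U_s(j)=V_s(D_s)+(1-x)x^{D_s-D_{s+1}}V_{s+1}(D_{s+1})-U_{s+1}(E_{s+1}).$$
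Sum $\det(U_s(E_s))$, with the weight given by \eqref{row}, over $E_1,E_2,\dots,E_h$ in this order. For $s<h$ the last term is, up to sign, the next column and can be dropped. For $s=h$ one has $U_{h+1}(0)=V_{h+1}(0)=0$. Column operations then leave $\det(V_s(D_s))$.
\end{proof}

For a polynomial $f(x_1,\dots,x_p)$ put
$$\Lambda(f)=\sum_{\nu_1\geq\dots\geq\nu_p\geq0}[x^\nu]\ f\prod_{i<j}(1-x_j/x_i).$$
The second lemma is a plactic Jacobi-Trudi identity, proved by the usual involution for the Littlewood-Richardson rule.

\begin{lemma}\label{JT}
Let $h_1\leq\dots\leq h_p$, and let $R_i$ run over the rows with letters $\leq h_i$. Let $\phi$ be constant on Knuth classes, with $\phi(R_p\cdots R_1)\neq0$ for finitely many choices only. Then $\Lambda\bigl(\sum\phi(R_p\cdots R_1)\prod x_i^{|R_i|}\bigr)$ is the sum of $\phi(R_p\cdots R_1)$ over the choices where $R_1,\dots,R_p$ are the rows of a tableau.
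\end{lemma}
\begin{proof}
We have to sum $\sgn(w)\phi$ over partitions $\nu$, permutations $w$, and rows with $|R_i|=\nu_i-i+w(i)$. List all letters in decreasing order, equal letters by increasing row index, and let $\omega$ be the word of their row indices. Start from the vector $(\nu_i-i)_i$ and lower coordinate $i$ by one for each letter $i$ of $\omega$. This walk ends at $(-w(i))_i$. Its coordinates stay distinct exactly when $w$ is the identity and the rows form a tableau of shape $\nu$.

Otherwise cut $\omega=\omega'\omega''$ at the first time when two coordinates $i,i+1$ are equal. Pair letters $i+1$ with later letters $i$, as parentheses. Each $i+1$ of $\omega'$ is paired inside $\omega'$. The unpaired letters of $\omega''$ form a word $i^a(i+1)^b$, which we change into $i^b(i+1)^a$ by moving the corresponding letters between $R_i$ and $R_{i+1}$. This is a power of a crystal operator on $\omega$, that is, a sequence of jeu de taquin slides between the two rows (see \cite{vL}), so it preserves the Knuth class. The moved letters are at most $h_i$, because the letter read at the end of $\omega'$ lies in $R_i$. The word $\omega'$ is unchanged and $w(i),w(i+1)$ are exchanged, so these terms cancel in pairs.
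\end{proof}

\subsection{Proof of Proposition \ref{rec}}
If $k=1$, row $r$ contains only letters $r$ and $L(T)$ is the shape of $T$. Let now $\kappa=k-1\geq1$ and $p=l-1$.

Write the first row of $T$ as $1^aR$, let $T^-$ consist of the other rows, and lower the letters of $R$ and $T^-$ by one. Then $R$ has letters $\leq\kappa$, $T^-\in\T(k,p)$, and $L(T)=(a+|R|,L(T^-R))$. Conversely, given such $R$ and $T^-$, let $R_1$ be the first row of $T^-$. The integer $a$ gives a tableau if and only if $a+|R|\geq L_1(R_1R)$, and the case of equality shows that $L_1(R_1R)=L_1(T^-R)$. Therefore $N_{k,l}(D)$ is the sum of $t^{D_1-|R|}$ over the pairs with $L(T^-R)=D'$.

We claim that for every $e\geq0$
\begin{equation}\label{claim}
\#\{(T^-,R):L(T^-R)=D',\ |R|\geq e\}=\#\{(R',T'):L(R'T'1^e)=D'\},
\end{equation}
where $T'\in\T(\kappa,p)$ and $R'$ is a row with letters $\leq\kappa+p$. The right side counts the $T'$ with $L(T'1^e)\subset D'$, that is, with $L(T')\subset D'$ and $|T'|_1+e\leq D_2$. So \eqref{claim} says that $|R|$ is distributed as $D_2-|T'|_1$, which is the proposition.

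By Lemmas \ref{det} and \ref{JT}, each side of \eqref{claim} is obtained by applying $\Lambda$ to a determinant \eqref{detf} at $D'$, in which $x_1,\dots,x_p$ mark the rows of the tableau. This determinant is multilinear and alternating in the series $\zeta^if_i$, which we call its rows. Put $\pi_j=\prod_{i=1}^j(1-x_iz)$. For the right side, the rows are
\begin{equation}\label{first}
\frac{z^e\zeta}{(1-z)\pi_p},\ \frac{\zeta^2}{(1-z)\pi_p},\ \dots,\ \frac{\zeta^\kappa}{(1-z)\pi_p},
\end{equation}
followed by $g''_j=\zeta^{\kappa+j}\pi_j/((1-z)\pi_p)$ for $1\leq j\leq p$.

For the left side, first mark $|R|$ by $x_0$. The rows are $\zeta^i/((1-x_0z)\pi_p)$ for $i\leq\kappa$, followed by $g'_j=\zeta^{\kappa+j}\pi_{j-1}/\pi_p$. For $i=\kappa,\dots,2$, adding $1-x_0$ times row $i-1$ to row $i$ turns the latter into $\zeta^i/((1-z)\pi_p)$. Now $x_0$ occurs in the first row only. Summing the coefficients of $x_0^e,x_0^{e+1},\dots$ we find the rows \eqref{first} again.

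The difference of the two determinants is thus a sum over $1\leq j\leq p$ of determinants whose last rows are
$$g'_1,\dots,g'_{j-1},\ g''_j-g'_j,\ g''_{j+1},\dots,g''_p,\qquad\text{with}\quad g''_j-g'_j=(1-x_j)\zeta^{\kappa+j-1}\pi_{j-1}/\pi_p .$$
For $j\geq2$ this row is $(1-x_j)(1-x_{j-1}z)g'_{j-1}$, and may be replaced by $-x_{j-1}(1-x_j)zg'_{j-1}$. So the $j$-th determinant is $x_{j-1}(1-x_j)f$, where the polynomial $f$ is symmetric in $x_{j-1},x_j,x_{j+1}$. Here $x_{j-1}$ is omitted if $j=1$, and $x_{j+1}$ if $j=p$.

Let $c(\alpha)=[x^\alpha]f\prod_{i<i'}(1-x_{i'}/x_i)$. It has finite support and vanishes if $\alpha_p<0$. By the symmetry of $f$ it also vanishes if $\alpha_j=\alpha_{j-1}+1$ or $\alpha_{j+1}=\alpha_j+1$. In $\Lambda(x_{j-1}(1-x_j)f)$ the sum over $\nu_{j+1}\leq\nu_j\leq\nu_{j-1}$ telescopes to
$$c(\dots,\nu_{j-1}-1,\nu_{j-1},\nu_{j+1},\dots)-c(\dots,\nu_{j-1}-1,\nu_{j+1}-1,\nu_{j+1},\dots)=0,$$
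where $\nu_{p+1}=0$ and the first term is absent if $j=1$. This proves \eqref{claim}.\qed

\subsection{Proof of Theorem \ref{main} for GOGAm pentagons}
Use Lemma \ref{tab} and iterate Proposition \ref{rec}. The successive partitions form a Magog array. If $l\leq k$ the exponent of $t$ is $\beta-1$, as required. If $k\leq l$ it is $\beta-1+D^k_2$. In that case put $D^0_2=n-1$. The only conditions on $D^r_1$ are $D^r_2\leq D^r_1\leq D^{r-1}_2$, so replacing every $D^r_1$ by $D^r_2+D^{r-1}_2-D^r_1$ is an involution on Magog arrays. It changes $\beta+D^k_2$ into $n+1-\beta$.\qed

\section{A family of symmetric polynomials}

\subsection{Notation}
Put $\bar x=1-x$ and
$$\sigma(x)=x\bar x,\qquad h_t(x)=\frac{\bar x}{1-tx},\qquad F(y,x)=(1-yx)(1-y\bar x)=\bar y+y^2\sigma(x).$$
The group $\B_l$ acts on functions of $\mathbf x=(x_1,\dots,x_l)$. It is generated by the transpositions and the flips $x_r\mapsto\bar x_r$, all of sign $-1$. We write $\Sym f=\sum_{g\in\B_l}gf$ and $\A f=\sum_{g\in\B_l}\sgn(g)\,gf$. For functions of one variable put
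$$\langle f_1,\dots,f_l\rangle=\A\bigl(f_l(x_1)f_{l-1}(x_2)\cdots f_1(x_l)\bigr).$$
This is multilinear and alternating, and it vanishes if some $f_r$ is a function of $\sigma$. With $\sigma_r=\sigma(x_r)$, let
\begin{gather*}
\Delta=\prod_r(1-2x_r)\prod_{r<s}(\sigma_s-\sigma_r),\\
H^-=\prod_{r<s}F(x_r,x_s),\qquad H^+=\prod_{r<s}F(\bar x_r,x_s),\qquad Q=H^+H^-.
\end{gather*}
The product $Q$ is invariant under $\B_l$. The polynomial $\Delta$ is antisymmetric under $\B_l$ and divides every such polynomial.

\subsection{The polynomials $\Omega_l$}
Let $\rho_r=1/\sigma_r$ and $J(\rho)=(\rho-1)^3/\rho$, and let $e_0,e_1,e_2,\dots$ be the sequence $1,\rho,J,\rho J,J^2,\rho J^2,\dots$ Define $\Omega_0=1$ and
$$\Omega_l(\mathbf x)=\det\bigl(e_{j-1}(\rho_r)\bigr)_{1\leq r,j\leq l}\Big/\prod_{r<s}(\rho_s-\rho_r).$$
For example $\Omega_1=\Omega_2=1$ and $\Omega_3=1-\sigma_1\sigma_2\sigma_3$. Determinants of this kind, and recursions like \eqref{red} below, are familiar from the six-vertex model at a cubic root of unity \cite{O}.

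\begin{lemma}\label{omega}
$\Omega_l$ is a symmetric polynomial in the $\sigma_r$, of degree at most $\lfloor(l-1)/2\rfloor$ in each, and it reduces to $\Omega_{l-1}$ when $\sigma_l=0$. Moreover
\begin{equation}\label{red}
\Omega_{l+2}(\mathbf x,y,1/y)=\Omega_l(\mathbf x)\prod_{r=1}^l\frac{F(\bar y,x_r)}{y}.
\end{equation}
\end{lemma}
\begin{proof}
The Laurent polynomial $e_j$ is monic of degree $j$, with a pole of order at most $\lfloor j/2\rfloor$ at $0$. So $\Omega_l$ is a Laurent polynomial in each $\rho_r$ with exponents between $-\lfloor(l-1)/2\rfloor$ and $0$, and it tends to $\Omega_{l-1}$ as $\rho_l\to\infty$.

The values of $\rho$ at $y$ and $1/y$ are $\rho'=1/(y\bar y)$ and $\rho''=-y^2/\bar y$. Together with $\rho'''=-\bar y^2/y$ they have sum $3$ and product $1$. Hence, for some $J_0$,
$$J(\rho)-J_0=(\rho-\rho')(\rho-\rho'')(\rho-\rho''')/\rho .$$
In the determinant of size $l+2$ replace $e_j$ by $e_j-J_0e_{j-2}=(J-J_0)e_{j-2}$ for $j\geq2$. It becomes block triangular, and equal to $(\rho''-\rho')\prod_r(J(\rho_r)-J_0)$ times the determinant of size $l$. Division by the Vandermonde product leaves the factors $1-\rho'''\sigma_r=F(\bar y,x_r)/y$.
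\end{proof}

\subsection{Two kernels}
Put
$$S_t=\prod_r\frac{x_r}{1-tx_r}\prod_{r<s}\frac{x_s-x_r}{1-x_rx_s},\qquad K_t=\Delta\,\Omega_{l+1}(\mathbf x,t)\prod_r\frac{\sigma_r}{F(t,x_r)} .$$
Note that $K_1=\Delta\Omega_l$. For $t=1$, formula \eqref{square} below corresponds to the identity which concludes the proof in \cite{Z}.

\begin{lemma}\label{symM}
For rational functions $g_r$ of one variable, let $g_r^*(x)=g_r(\bar x)/\sigma(x)$. Then
$$\Sym\Bigl(S_t\prod_r\bigl(g_r(x_r)-g_r(\bar x_r)\bigr)\Bigr)=\frac{K_t\,\Omega_l}{Q}\,\langle g_1^*,\dots,g_l^*\rangle .$$
\end{lemma}
\begin{proof}
Let $\eta=(-1)^{l(l+1)/2}$. Summing over permutations gives $S_t\,\A(\prod g_r(x_r))$, which is $\eta S_t\langle g_1^*,\dots,g_l^*\rangle\prod\sigma_r$. Now $\eta S_t=Y_l\,\Delta/(Q\prod F(t,x_r))$ with
$$Y_l=\prod_r\frac{x_r(1-t\bar x_r)}{2x_r-1}\prod_{r<s}\psi(x_r,x_s),\qquad\psi(y,x)=\frac{(1-\bar yx)(1-y\bar x)(1-\bar y\bar x)}{x+y-1}.$$
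So we must prove that, when $g$ runs over the $2^l$ products of flips,
\begin{equation}\label{square}
\sum_g gY_l=\Omega_l(\mathbf x)\,\Omega_{l+1}(\mathbf x,t).
\end{equation}
Both sides are $1$ for $l=0,1$. The left side times $\Delta$ is an antisymmetric polynomial, so the left side is a symmetric polynomial in the $\sigma_r$. Since $Y_l=O(x_1^{2l-1})$, it has degree at most $l-1$ in $\sigma_1$, and so has the right side.

Put $x_1=y$ and $x_2=1/y$. The terms in which $x_1$ or $x_2$ is flipped vanish. One computes
$$Y_2(y,1/y)=F(\bar y,t)/y,\qquad\psi(y,x)\,\psi(1/y,x)=\bigl(F(\bar y,x)/y\bigr)^2,$$
so the two sides agree there, by \eqref{red} and induction. By symmetry they agree at the $2(l-1)\geq l$ values $\sigma(1/x_r)$, $\sigma(1/\bar x_r)$ of $\sigma_1$, where $r\geq2$. Hence they are equal.
\end{proof}

\section{Contour integrals}

\subsection{Moving the contours}
Let $\varepsilon>0$ be small, and let $t,u,v$ be complex numbers within $\varepsilon^{l+2}$ of $1$. This suffices for proving polynomial identities. The word \emph{near} means at distance $O(\varepsilon^{l+2})$. We write $\oint I$ for the integral of $I\prod dx_r/(2\pi\mathrm i)$ over the torus $|x_r|=\varepsilon^r$.

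An irreducible factor of $Q$ has the form $1-x_r'x_s'$, with $r<s$, where each $x'$ is $x$ or $\bar x$. We parametrize its zero curve by $x_r'=y$, $x_s'=1/y$.

\begin{definition}
Let $I$ be a rational function whose denominator is a product of distinct factors of $Q$ and of factors $x_r-c$, with constants $c$ near $0$ or $1$. We say that $I$ is tame in $x_j$ if
\begin{enumerate}
\item $I=O(x_j^{-2})$ as $x_j\to\infty$;
\item for each factor $1-x_r'x_s'$ with $j\in\{r,s\}$, the residue of $I\,dx_r\,dx_s$ along its zero curve is a form in $y$ whose only poles on the Riemann sphere are at constants near $1$.
\end{enumerate}
It is tame if it is tame in every variable.
\end{definition}

\begin{lemma}\label{move}
If $I$ is tame in $x_l$, flipping $x_l$ does not change $\oint I$. If $I$ and $I'$ are tame and $\Sym I=\Sym I'$, then $\oint I=\oint I'$.
\end{lemma}
\begin{proof}
Consider the products of circles with distinct radii in $\{\varepsilon,\dots,\varepsilon^{l+1}\}$, each circle being counterclockwise around $0$ or clockwise around $1$. These tori avoid the poles of $I$. Each $\oint gI$ is the integral of $I$ over one of them, and one can pass between any two by changing one circle at a time. So it is enough to show that the circle of $x_j$ can be changed when $I$ is tame in $x_j$.

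By (1), the integral in $x_j$ over any of these circles is the sum of the residues at the constant poles near $0$ and at some of the poles coming from $Q$. Which of the latter occur does not depend on the position of the other variables on their circles. Two choices therefore differ by a signed sum of residues as in (2). The denominator of such a residue has no factor linking $y$ to the other $l-2$ variables. It is thus continuous on the remaining torus, and we may integrate first in $y$. All its poles lie on the same side of the contour, so the integral is zero.
\end{proof}

\subsection{Two tame families}
\begin{lemma}\label{tameM}
Let $e\geq1$. Suppose that the rational functions $g_r$ have poles only at $0$ and $1$, of order at most $e$, and are $O(x^{-e-1})$ at infinity. Then $S_t\prod g_r(x_r)$ is tame.
\end{lemma}
\begin{proof}
Condition (1) holds since $S_t$ is bounded at infinity in each variable. On the curve $x_r=y$, $x_s=1/y$ the factors linking $y$ to another variable cancel. The residue is proportional to
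$$\frac{(1-y^2)\,g_r(y)\,g_s(1/y)}{y(1-ty)(y-t)}\,dy,$$
which is regular at $0$ and $\infty$.
\end{proof}

\begin{lemma}\label{tameG}
The function $I=(K_t/H^-)\prod x_r^{-i_r}\bar x_r^{-b_r}$ is tame in $x_j$ provided that $i_j+b_j\geq l+3$ and that, for all $r<s$ with $j\in\{r,s\}$,
\begin{equation}\label{ineq}
i_s+b_s\geq i_r+l+2,\qquad i_r+b_r\geq\max(i_s,b_s)+l+1 .
\end{equation}
The same then holds for $I/(1-ux_1)$ and, if $j=l$, for $I\prod_{r<l}h_v(x_r)$.
\end{lemma}
\begin{proof}
By Lemma \ref{omega}, $K_t/H^-=O(x_j^{l+1})$, which gives (1). The curves to consider are $x_r=y$ with $x_s=1/y$ or $\bar x_s=1/y$. We apply \eqref{red} to $\Omega_{l+1}(\mathbf x,t)$ and collect the factors which depend on $y$, ignoring signs.

The residue of $(1-2x_r)(1-2x_s)(\sigma_s-\sigma_r)/F(x_r,x_s)$ is $y^{-4}(1-2y)\bar y(1+y^3)$. The factors involving $t$ give
$$\frac{F(\bar y,t)\,\sigma(y)\,\sigma(1/y)}{y\,F(t,y)\,F(t,1/y)}=\frac{\bar y^2}{(1-ty)(t-y)} .$$
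Any other variable $x=x_c$ contributes to $K_t$ the product
$$y^{-3}(y-x)(y-\bar x)(1-yx)(1-y\bar x)(1-\bar yx)(1-\bar y\bar x).$$
In $H^-$ it is linked to $x_r$ by $(1-yx)(1-y\bar x)$ if $c>r$, and by $(1-yx)(1-\bar yx)$ if $c<r$. It is linked to $x_s$ by $y^{-2}(y-x)(1-\bar y\bar x)$ if $c<s$. If $c>s$ it is linked to $x_s$ by $y^{-2}(y-x)(y-\bar x)$ or $y^{-2}(1-\bar yx)(1-\bar y\bar x)$, according to the curve. In every case four different factors among the six cancel, and $y^{-1}$ times a quadratic polynomial remains.

The residue is therefore
$$y^{\,i_s+b_s-i_r-l-2}\ \bar y^{\,-b_r-\gamma}\ \Pi(y)\ \frac{\bar y^2}{(1-ty)(t-y)}\,dy,$$
where $\gamma\in\{i_s,b_s\}$ and $\Pi$ is a polynomial of degree at most $2l+1$. The inequalities \eqref{ineq} make it regular at $0$ and at $\infty$. The extra factors in the statement multiply it by $1/(1-uy)$, by $h_v(y)$, or by functions independent of $y$, which preserves (2).
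\end{proof}

\section{Magog arrays}

From now on $l\leq k$. Consider paths with steps $(-1,0)$ and $(0,-1)$ in the region $\{(a,s):a\geq s\geq1\}$. We call $s$ the level and the line $a=s$ the wall. Encode $D^r$ by the path which starts at $(n-1+r,\mu_r)$, goes left on each level $s$ as far as the abscissa $n-1+r-D^r_s$, and ends on level $1$. Magog arrays are then exactly the families of disjoint paths with these starting points, and their ends have abscissas $1\leq a_1<\dots<a_l$. This encoding is classical for trapezoids, see \cite{F}.

\begin{lemma}\label{path}
Let $A\geq\mu\geq1$, $a\geq1$ and $g(x)=x^{-A-1}\bar x^{-\mu}/h_u(x)$. The paths from $(A,\mu)$ to $(a,1)$, with weight $u$ for each point on the wall, have total weight
$$\oint x^a\,h_u(x)\bigl(g(x)-g(\bar x)\bigr).$$
\end{lemma}
\begin{proof}
Call this integral $Z(A,\mu)$. Then $Z(A,1)$ is $u$ if $a=1$, $1$ if $1<a\leq A$, and $0$ otherwise. For $A>\mu\geq2$ we have $Z(A,\mu)=Z(A-1,\mu)+Z(A,\mu-1)$, because $x+\bar x=1$. For $A=\mu\geq2$ we have $Z(\mu,\mu)=uZ(\mu,\mu-1)$, because $(1-u\bar x)g=\sigma^{-\mu-1}F(u,x)$ is a function of $\sigma$. These relations determine the total weight.
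\end{proof}

By the Lindstr\"om-Gessel-Viennot lemma \cite{St}, the weight of the disjoint families with given ends is the determinant of the weights of single paths. We sum over the ends by Littlewood's identity \cite[I.5, Example 4]{Mac}, in the form
\begin{equation}\label{little}
\sum_{1\leq a_1<\dots<a_l}\det\bigl(x_r^{a_j}h_t(x_r)\bigr)=S_t .
\end{equation}
Put
$$w_r(x)=x^{-n-r}\bar x^{-\mu_r},\qquad\omega_r(x)=w_r^*(x)=x^{-\mu_r-1}\bar x^{-n-r-1}.$$

\begin{prop}\label{magog}
The sum of $t^{\beta-1}$ over the Magog arrays is $\oint I$, for a tame function $I$ with $\Sym I=K_t\Omega_l\langle\omega_1,\dots,\omega_l\rangle/Q$.
\end{prop}
\begin{proof}
The number of horizontal steps on level $1$ is $\beta-1$. Take $u=1$ in Lemma \ref{path}. The paths ending at $(a,1)$ with at least $j$ such steps correspond to the paths ending at $(a+j,1)$. So giving these steps the weight $t$ replaces $x^a$ by $\sum_jt^j(x^{a+j}-x^{a+j+1})=x^ah_t(x)$. By \eqref{little} we can take $I=S_t\prod(w_r(x_r)-w_r(\bar x_r))$. Since $r+\mu_r\geq l+1$, Lemma \ref{tameM} applies with $e=n+l$. Lemma \ref{symM} gives $\Sym I$.
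\end{proof}

\section{Gog pentagons}

\subsection{An integral formula}
In this subsection we assume that $t=1$ or $v=1$. Put
$$\G(P)=\oint\frac{K_t\,P}{H^-}\prod_rh_v(x_r),\qquad[i,d]_r=x_r^{-i}\,\bar x_r^{-d-l-1}.$$
Fix integers $f_1\leq\dots\leq f_l$ with $f_r\geq r$, and consider the strips such that $X^r_j=n+1-r$ for $j\geq f_r$. We call these entries frozen. Let $Z_i(d)$ be the sum of
$$t^{X^1_1-1}\,v^{\#\{j<i\,:\,X^l_j=j+1-l\}}$$
over those of height $i$ with top row $X^r_i=d_r$. Here $d$ is any strictly decreasing sequence with $i+1-r\leq d_r\leq n$, and $d_r=n+1-r$ if $f_r\leq i$. The following formula is modelled on the one for Gog trapezoids in \cite{Z}; for $i\leq l$ the proof uses a form of Fischer's formula for monotone triangles, see \cite{F}.

\begin{prop}\label{gog}
For $l\leq i\leq m$ one has $Z_i(d)=\G\bigl(\prod_r[\min(i,f_r),d_r]_r\bigr)$.
\end{prop}
\begin{proof}
Let $\xi=1-1/t$, so that $1-t\bar x=t(x-\xi)$. For $i>l$ put $\G_i=\G$. For $i\leq l$ define, in the variables $x_1,\dots,x_i$,
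$$\G_i(P)=\frac1t\oint P\prod_{r<s\leq i}(x_s-x_r)(1-\bar x_rx_s)\prod_{r\leq i}\frac{x_r\,\bar x_r^{\,l+1}}{x_r-\xi}.$$
In a fixed neighbourhood of the origin our integrands have poles only on $x_r=0$ and $x_r=\xi$, so the radii may be taken equal.

First, $\G_l$ and $\G$ agree on products $\prod[i_r,d_r]_r$ with all $i_r\leq l$. Indeed the integrand of $\G$ is that of $\G_l$ multiplied by
$$U=t\,\Omega_{l+1}(\mathbf x,t)\prod_r\frac{(1-2x_r)h_v(x_r)}{t(1-tx_r)\bar x_r^{\,l}}\prod_{r<s}\frac{1-x_r-x_s}{(1-x_rx_s)(1-x_r\bar x_s)(1-\bar x_rx_s)},$$
which is symmetric and holomorphic around the origin. The integrand of $\G_l$ is a holomorphic function times $\prod_{r<s}(x_s-x_r)/\prod_r\pi(x_r)$, with $\pi(x)=x^{l-1}(x-\xi)$. If $\pi$ had $l$ distinct roots, only permutations of these roots would contribute, and $U$ would come out of the integral as its value there. By continuity it comes out as $U(\xi,0,\dots,0)=h_v(\xi)=1$.

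We now prove the formula with $\G_i$ in place of $\G$, for all $1\leq i\leq m$, by induction. For $i=1$ both sides are $t^{d_1-1}$. Let $d$ be a top row of height $i+1\leq m$, and $c$ the row below it. The entries $c_r$ with $f_r\leq i$ are frozen. The others range over
$$d_{r+1}\leq c_r\leq e_r:=\min(d_r,c_{r-1}-1),$$
where $c_0=\infty$ and $d_{l+1}$ stands for $i+1-l$. These ranges are not empty. We claim that summing over $c_r,c_{r+1},\dots$ gives
\begin{equation}\label{partial}
\G_{i+1}\Bigl(\prod_{s<r}[\min(i,f_s),c_s]_s\cdot[i+1,e_r]_r\cdot\prod_{s>r}[i+1,d_s]_s\Bigr).
\end{equation}
For the first $r$ with $f_r>i$ one has $e_r=d_r$, so this will finish the proof. If there is no such $r$, neither side changes from $i$ to $i+1$. We prove the claim by descending induction on $r$.

\emph{Start for $i<l$.} Here $r=i+1$ and there is nothing to sum. In the Vandermonde determinant of $\G_{i+1}$, replace the column $x^i$ by $x^{i-1}(x-\xi)$. A term in which this column is given to $x_s$ with $s\leq i$ has no pole in $x_s$. The remaining terms have a simple pole at $x_{i+1}=0$, whose residue is the integrand of $\G_i$.

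\emph{Start for $i\geq l$.} Here $r=l$. From $[i,c]=[i+1,c]-[i+1,c-1]$ we get
\begin{equation}\label{wall}
(v-1)[i,i+1-l]_l+\sum_{c=i+1-l}^{e_l}[i,c]_l=[i+1,e_l]_l-\frac{\sigma_l^{-i-1}}{h_v(x_l)} .
\end{equation}
The last term gives an integrand which changes sign when $x_l$ is flipped. It is tame in $x_l$ by Lemma \ref{tameG}. Indeed $i_l=b_l=i+1$, and for $s<l$ we have $i_s\leq i$, $b_s=c_s+l+1$ and $i_s+c_s\geq i+1$; for a frozen entry the last inequality follows from $f_s\geq s$. By Lemma \ref{move} its integral is zero.

\emph{From $r+1$ to $r$.} Writing $a=d_{r+1}$, we have
\begin{multline*}
\sum_{c=a}^{e_r}[i,c]_r\,[i+1,\min(a,c-1)]_{r+1}\\
=[i+1,e_r]_r\,[i+1,a]_{r+1}-(1-x_r\bar x_{r+1})\,[i+1,a]_r\,[i+1,a]_{r+1}.
\end{multline*}
The last term gives an integrand which is antisymmetric in $x_r,x_{r+1}$, so its integral is zero. This proves \eqref{partial}.
\end{proof}

\subsection{Summing over the top row}
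Fix $m$. For $0\leq p\leq l$ and $n\geq m$ define
$$P_{l,p,n}=\sum_b v^{\chi(b_l=m+2)}\prod_{r=1}^lx_r^{-m+\max(l-p-r,0)}\,\bar x_r^{-b_r},$$
where $\chi$ is the indicator function, and the sum is over $n+l+1\geq b_1>\dots>b_l\geq m+2$ with $b_r=n+l+2-r$ for $r\leq l-p$. Take $f_r=k+r$ and $p=k+l-m\geq1$. Lemma \ref{strip} and Proposition \ref{gog} show that, for $v=1$,
\begin{equation}\label{pent}
\sum_{\text{Gog pentagons}}t^{X_{1,1}-1}=\G(P_{l,p,n}).
\end{equation}
In terms of $p$ one has $\mu_r=m+1-r-\max(r-p,0)$, so the functions $\omega_r$ depend on $p$ and $n$ but not on $l$. With $\tau=\bar x/x$,
\begin{equation}\label{tau}
\omega_{r-1}=\tau\,\omega_r\quad(r\leq p),\qquad\omega_{r-1}=\tau(1+\tau)\,\omega_r\quad(r>p).
\end{equation}
Put $\Psi(P)=\A\bigl(H^+P\prod_rh_v(x_r)\bigr)$. The image by $\Sym$ of the integrand of $\G(P)$ is $K_t\Psi(P)/Q$.

\begin{prop}\label{key}
For $1\leq p\leq l$ one has $\Psi(P_{l,p,n})=\Omega_l\,\langle h_v\omega_1,\dots,h_v\omega_l\rangle$.
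\end{prop}

The case $p=l$ was suggested by the unbounded Littlewood-type identity of Fischer and H\"ongesberg \cite{FH}. The case $p=1$ is close in spirit to an antisymmetrizer identity conjectured by Fischer and Riegler and proved in \cite{FR}.

\begin{proof}
We use induction on $l$. For $l=1$, \eqref{wall} gives $h_vP_{1,1,n}=h_v\omega_1-\sigma^{-m-1}$, and $\A$ kills the last term.

Let $p<l$. Then $P_{l,p,n}=x_1^{1-l}\omega_l(x_1)P_{l-1,p,n}(x_2,\dots,x_l)$. The factors $F(\bar x_1,x_s)$ of $H^+$ have a product which is invariant under the group $\B_{l-1}$ acting on $x_2,\dots,x_l$. So we may antisymmetrize in these variables first and use the induction hypothesis. By \eqref{red},
$$x_1^{1-l}\,\Omega_{l-1}(x_2,\dots,x_l)\prod_{s>1}F(\bar x_1,x_s)=\Omega_{l+1}(\mathbf x,1/x_1).$$
Write $\Omega_{l+1}(\mathbf x,1/x)=\Theta(\tau)$. As $\sigma(1/x)=-\tau(1+\tau)$, this is a polynomial of degree at most $\lfloor l/2\rfloor$ in $\tau(1+\tau)$, with constant term $\Omega_l$. Its coefficients are invariant under $\B_l$ and can be treated as scalars. We obtain, for any function $\phi$,
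\begin{equation}\label{peel}
\Psi\bigl(\phi(x_1)P_{l,p,n}\bigr)=\langle h_v\omega_1,\dots,h_v\omega_{l-1},\ h_v\,\omega_l\,\phi\,\Theta(\tau)\rangle .
\end{equation}
Take $\phi=1$. It remains to see that $\omega_l\,\tau^j(1+\tau)^j$ is a linear combination of $\omega_1,\dots,\omega_{l-1}$ when $1\leq j\leq l/2$. If $j\leq l-p$ it is $\omega_{l-j}$, by \eqref{tau}. Otherwise it is $\omega_p$ times a polynomial in $\tau$ of degree $2(j-l+p)\leq2p-l\leq p-1$, hence a combination of $\omega_1,\dots,\omega_p$.

Let now $p=l\geq2$, and denote by $C_n$ the bracket in the statement. Replacing $n$ by $n-1$ multiplies each $\omega_r$ by $\bar x$, and $\bar x\omega_r+\bar x\omega_{r+1}=\omega_r$. Hence
$$C_n-C_{n-1}=\langle h_v\omega_1,\dots,h_v\omega_{l-1},h_v\,x\,\omega_l\rangle,$$
which is the bracket for $p=l-1$. For $n=m-1$ we have $h_v\omega_1-(v-1)h_v\omega_2=\sigma^{-m-1}$, so $C_{m-1}=0$. Since $P_{l,l,n}=\sum_{n'=m}^nP_{l,l-1,n'}$, the result follows from the case $p=l-1$.
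\end{proof}

\subsection{Proof of Theorem \ref{main} for Gog pentagons}
Let $l\leq k$ and $v=1$. The monomials $\prod x_r^{-i_r}\bar x_r^{-b_r}$ of $P_{l,p,n}$ satisfy
$$l\leq i_1\leq\dots\leq i_l\leq m,\qquad m+2\leq b_l<\dots<b_1,$$
so the integrand of \eqref{pent} is tame by Lemma \ref{tameG}. By Proposition \ref{key} its image by $\Sym$ is $K_t\Omega_l\langle\omega_1,\dots,\omega_l\rangle/Q$. Proposition \ref{magog} and Lemma \ref{move} now show that $X_{1,1}$ is distributed on Gog pentagons as $\beta$ is on Magog arrays.

The case $k\leq l$ follows by reflection. This changes the bottom entry $b$ into $n+1-b$, while the definition of Magog arrays is symmetric in $k$ and $l$.\qed

\section{Minima and maxima}

We prove Theorem \ref{kratt}. Here $k=m$, $p=l$ and $t=1$. We define $w_r$ and $\omega_r$ with $\mu_r=m+1-r$ for all $r\geq1$.

\subsection{Reductions}
If $l=1$ and $n=m$, the entries $X^1_m=n$ and $D^1_m=0$ are forced and have weight $uv$. Removing them lowers $m$ by one, or leaves nothing if $m=1$. So we assume that $l\geq2$ or $n>m$.

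Both $G_l$ and $M_l$ have degree at most $m+1-l$ in $v$. The coefficient of $v^{m+1-l}$ comes from the objects whose $l$-th diagonal is minimal. For $l=1$ it is $1$ on both sides. For $l\geq2$, deleting this diagonal shows that it is $G_{l-1}(u,1)$ and $M_{l-1}(u,1)$ respectively. By induction on $l$, it is therefore enough to compare the coefficients of $(v-1)^j$ for $0\leq j\leq m-l$.

\subsection{The Magog side}
The coefficient of $(v-1)^j$ in $M_l$ counts each array $\binom zj$ times, where $z$ is the exponent of $v$. Let $(A,\mu_l)$ be the start of the last path, and move it to $(A+j,\mu_l-j)$. If $z<\mu_l$, the old path leaves the half plane $a\geq A$ from the point $(A,\mu_l-z)$, which can be reached in $\binom zj$ ways from the new start. The case $z=\mu_l$ corresponds to the $\binom{\mu_l}j$ new paths which end in this half plane. These portions of paths meet neither the other paths nor the wall, since $A>\mu_l$.

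So the coefficient counts the disjoint families with the new start. By Lemma \ref{path} and \eqref{little} it is
$$\oint S_u\prod_r\bigl(g_r(x_r)-g_r(\bar x_r)\bigr),\qquad g_r=w_r/h_u\ \ (r<l),\quad g_l=w_{l+j}/h_u .$$
Since $l+j\leq m$, the integrand is tame by Lemma \ref{tameM} with $e=n+m$. As $\sigma(x)/F(u,x)=h_u(x)h_u(\bar x)$, Lemma \ref{symM} shows that its image by $\Sym$ is
\begin{equation}\label{final}
\frac{K_1\,\Omega_{l+1}(\mathbf x,u)}{Q}\,\langle h_u\omega_1,\dots,h_u\omega_{l-1},h_u\omega_{l+j}\rangle .
\end{equation}

\subsection{The Gog side}
For $1\leq a\leq m$, the strips with at least $a$ entries equal to $n$ are given by $f_1=m+1-a$ and $f_r=m+1$ for $r\geq2$. By Proposition \ref{gog} their generating function in $v$ is $\G(x_1^{a-1}P_{l,l-1,n})$. This integral vanishes for $a>m$, as there is then no pole at $x_1=0$. Summing with the weights $u^a-u^{a-1}$ gives
$$G_l(u,v)=\G(P),\qquad P=P_{l,l,n}+\frac{u-1}{1-ux_1}\,P_{l,l-1,n}.$$

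We have $h_v=\sum_{i\geq0}(v-1)^i\tau^{-i}$. So the coefficient of $(v-1)^j$ in the integrand is a combination of functions of the form $I$ or $I/(1-ux_1)$ as in Lemma \ref{tameG}. Their exponents are $(m-j_r,\,b_r+j_r)$, with $0\leq j_r\leq m-l$ and $b_1>\dots>b_l\geq m+2$. These satisfy the inequalities of that lemma, so the coefficient is tame.

Put $\eta=u-1$, so that $h_u=\tau/(\tau-\eta)$ and $(u-1)x/(1-ux)=\eta/(\tau-\eta)$. We use Proposition \ref{key} for the first term of $P$, and \eqref{peel} with $p=l-1$ for the second (for $l=1$ that formula is immediate). This gives
$$\Psi(P)=\Bigl\langle h_v\omega_1,\dots,h_v\omega_{l-1},\ h_v\omega_l\Bigl(\Theta(0)+\frac{\eta\,\Theta(\tau)}{\tau-\eta}\Bigr)\Bigr\rangle .$$
The inner factor differs from $\Theta(\eta)h_u$ by a polynomial in $\tau$ of degree at most $l-1$ without constant term. By \eqref{tau} this polynomial does not contribute. Moreover $\Theta(\eta)=\Omega_{l+1}(\mathbf x,u)$. Finally $\omega_r=h_u(\omega_r-\eta\,\omega_{r+1})$, and similarly for $v$, so that
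\begin{align*}
\langle h_v\omega_1,\dots,h_v\omega_{l-1},h_uh_v\omega_l\rangle&=\langle h_uh_v\omega_1,\dots,h_uh_v\omega_l\rangle\\
&=\langle h_u\omega_1,\dots,h_u\omega_{l-1},h_uh_v\omega_l\rangle .
\end{align*}
Since $h_v\omega_l=\sum_j(v-1)^j\omega_{l+j}$, the coefficient of $(v-1)^j$ in $K_1\Psi(P)/Q$ is \eqref{final}. By Lemma \ref{move} the coefficients of $(v-1)^j$ in $G_l$ and $M_l$ are equal, and Theorem \ref{kratt} follows.\qed

\end{document}
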